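\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Q}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\M}{\mathcal M}
\newcommand{\Dt}{\mathrm D_t}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
\Large Existence theory for compressible shear thinning fluids\\[1ex]
\large Claude. Autonomous unpublished manuscript
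\end{center}

\noindent\textbf{Abstract:}
We study the unsteady motion of a compressible fluid with pressure $\rho^\gamma$ and viscous stress $S=(1+|\ep(v)|)^{p-2}\ep(v)$ in a bounded Lipschitz domain $G\subset\R^3$. We prove that global weak solutions exist for all data of finite energy, vacuum included, whenever
\[
\tfrac85<p\le2,\qquad \gamma>\tfrac{3p}{5p-8}.
\]
No bound on $\Div v$ is imposed, and the equations contain no defect measure. The proof carries the $L^\infty$-truncation and the pressure decomposition over from the incompressible theory. One part of the pressure is confined to a set of small capacity. The concentrations of the remaining part are balanced by the stress of a corrector which varies slowly along the flow.

\medskip
\noindent\textbf{Keywords:} compressible non-Newtonian fluids, power law, weak solution, vacuum, $L^\infty$-truncation, pressure decomposition

\section{Introduction}

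Let a viscous barotropic fluid fill a bounded Lipschitz domain $G\subset\R^3$, and put $\Q=(0,T)\times G$. Its density $\rho\ge0$ and its velocity $v$ obey
\begin{equation}\label{sys}
\left\{\begin{aligned}
\partial_t\rho+\Div(\rho v)&=0&&\text{in }\Q,\\
\partial_t(\rho v)+\Div(\rho v\otimes v)&=\Div S-\nabla\pi&&\text{in }\Q,\\
v&=0&&\text{on }(0,T)\times\partial G,\\
(\rho,\rho v)(0)&=(\rho_0,\rho_0v_0)&&\text{in }G.
\end{aligned}\right.
\end{equation}
The pressure is $\pi=\rho^\gamma$. The viscous stress $S$ is a function of the symmetric gradient $\ep(v)$, the standard example being the power law
\begin{equation}\label{power}
S(\ep(v))=(1+|\ep(v)|)^{p-2}\ep(v).
\end{equation}
The fluid is Newtonian for $p=2$ and shear thinning for $p<2$.

For incompressible fluids the existence theory has advanced through a series of exponents. Ladyzhenskaya \cite{La} and J.-L.~Lions \cite{JL} treated $p\ge\frac{11}5$, where the velocity is an admissible test function. Periodic flows with $p>\frac95$ are covered in \cite{MNRR}. Below $\frac95$ the energy no longer controls even the flux $|v|^2v$ of the kinetic energy. Wolf \cite{Wo} reached $p>\frac85$ by testing with bounded truncations of the velocity, a device used for steady flows in \cite{FMS}. Breit \cite{Br} adapted this method to stochastic forcing and obtained the same bound. The Lipschitz truncation gives $p>\frac65$ in the deterministic case \cite{DRW}.

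For compressible Newtonian fluids, weak solutions were constructed by P.-L.~Lions \cite{PL} and by Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}. Their compactness argument for the density uses the linearity of $S$. For nonlinear $S$ the closest results known to us are the following.
\begin{itemize}
\item Weak solutions exist if the constitutive law forces $\Div v$ to be bounded or nearly so. Mamontov \cite{Ma} assumes exponential growth of $S$ and a linear pressure. Feireisl, Liao and M\'alek \cite{FLM} assume $p\ge\frac{11}5$ and a bulk viscosity which blows up at a finite value of $|\Div v|$.
\item There are results for a Stokes-type system without inertia \cite{PS}, for steady flows \cite{BS} and in one space dimension \cite{BBS,LYZ}.
\item Dissipative solutions, which allow for a defect, are constructed in \cite{AFN}; see also \cite{BLS}.
\end{itemize}
The existence of weak solutions to \eqref{sys}--\eqref{power} with $p\ne2$ is recorded as an open problem in \cite{BS}. We solve it for $\frac85<p\le2$ and $\gamma>\frac{3p}{5p-8}$; see Theorem \ref{main}. The lower bound on $p$ is the one of \cite{Wo,Br}.

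We start from the scheme of \cite{Br,Wo}. There the equation is tested with a sum of $L$ dyadic truncations of a velocity difference. The derivatives of the cut-offs have disjoint supports, so the error they cause has relative size $1/L$. This test function is not solenoidal, and the pressure must be split into parts which can be paired with it. A truncation of the velocity is compatible with any density, even one that vanishes. The difficulty lies in the pressure, which is now a prescribed function of $\rho$ and is a priori only bounded in $L^1$. We deal with it in two steps, and these are the new part of the paper.
\begin{itemize}
\item After removal of a set of small capacity, the pressure is as integrable as the viscous stress. The cut-off has a controlled material derivative (Theorem \ref{cut}).
\item The remaining pressure may still concentrate, and its work against the truncated velocity has no sign. Up to an almost divergence-free tensor, we write the concentrating part as the viscous stress of a corrector $w_n$ with negligible inertia (Theorem \ref{dec}). If $w_n$ is subtracted from the velocity before truncating, monotonicity supplies the sign.
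\end{itemize}
Several further ideas are borrowed. Two-point kernels in the compactness theory of the density go back to Bresch and Jabin \cite{BJ}. Our bound on the pressure oscillations is a variant of Feireisl's oscillation defect measure \cite{Fe}. The use of the power $1/\gamma$ to propagate compactness is due to Bresch and Burtea \cite{BB}. The regularization in time is that of Landes \cite{Lan}, and the appendix uses the convexity argument of Alt and Luckhaus \cite{AL}.

Section 2 contains the main theorem and the notation. Section 3 is devoted to the pressure. In Section 4 we solve a stabilized system, and in Section 5 we remove the stabilization. The appendix provides the chain rule which takes the place of It\^o's formula in \cite{Br}.

\section{Framework \& main theorem}

We assume that $S=\nabla F$, where $F$ is a strictly convex $C^1$ function on the symmetric $3\times3$ matrices with $F(0)=0$, $S(0)=0$ and
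\begin{equation}\label{S}
S(A):A\ge c_1|A|^p-c_2,\qquad |S(A)-S(B)|\le c_2|A-B|^{p-1}
\end{equation}
for some $c_1,c_2>0$. For $1<p\le2$ this includes \eqref{power} and $S(A)=|A|^{p-2}A$. Stresses and their potentials are applied to general matrices through the symmetric part, so that $S(\nabla v)=S(\ep(v))$. The data satisfy
\begin{equation}\label{data}
\rho_0\ge0,\qquad E_0:=\int_G\Big(\frac12\rho_0|v_0|^2+\frac{\rho_0^\gamma}{\gamma-1}\Big)dx<\infty .
\end{equation}

\begin{definition}[Solution]\label{def}
A pair $(\rho,v)$ is a finite energy weak solution to \eqref{sys} if
\begin{enumerate}
\item[(a)] $0\le\rho\in C_w([0,T];L^\gamma(G))$, $v\in L^p(0,T;W^{1,p}_0(G))$ and $\rho v\in C_w([0,T];L^{\frac{2\gamma}{\gamma+1}}(G))$;
\item[(b)] for all $\varphi\in C_c^\infty([0,T)\times\R^3)$,
\[
\int_\Q\rho\,(\partial_t\varphi+v\cdot\nabla\varphi)+\int_G\rho_0\varphi(0)=0;
\]
\item[(c)] for all $\phi\in C_c^\infty([0,T)\times G)^3$,
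\[
\int_\Q\big(\rho v\cdot\partial_t\phi+\rho v\otimes v:\nabla\phi+\rho^\gamma\Div\phi-S(\nabla v):\nabla\phi\big)+\int_G\rho_0v_0\cdot\phi(0)=0;
\]
\item[(d)] for a.e.\ $t\in(0,T)$,
\[
\int_G\Big(\frac12\rho|v|^2+\frac{\rho^\gamma}{\gamma-1}\Big)(t)+\int_0^t\!\!\int_GS(\nabla v):\nabla v\le E_0 .
\]
\end{enumerate}
\end{definition}

\begin{theorem}[Existence]\label{main}
Let $G\subset\R^3$ be a bounded Lipschitz domain and $T>0$. Let $S$ be as above, with
\begin{equation}\label{range}
\frac85<p\le2,\qquad\gamma>\frac{3p}{5p-8}.
\end{equation}
Then \eqref{sys} has a finite energy weak solution for all data satisfying \eqref{data}.
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item Condition \eqref{range} implies $\gamma>3>p'$. Hence the continuity equation also holds in the renormalized sense of \cite{DL}.
\item The role of \eqref{range} is to put $\rho v$ into a space better than $L^{p'}(\Q)$. We do not treat $\frac65<p\le\frac85$ or smaller values of $\gamma$.
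\end{itemize}
\end{remark}

\paragraph{The stabilized system.}
Put $m=\gamma+1>4$. For $0<\alpha\le1$ and symmetric $A$ let $S_\alpha(A)=S(A)+\alpha|A|^{m-2}A$, with potential $F_\alpha=F+\frac\alpha m|\cdot|^m$. We replace the momentum equation by
\begin{equation}\label{stab}
\partial_t(\rho v)+\Div(\rho v\otimes v)+\alpha|v|^{m-1}v=\Div S_\alpha(\nabla v)-\nabla\pi .
\end{equation}
An \emph{$\alpha$-solution} is a solution of the resulting system in the sense of Definition \ref{def}, with the dissipation $S_\alpha(\nabla v):\nabla v+\alpha|v|^{m+1}$ in (d), such that $\pi\in L^{m'}(\Q)$.

We regard $\overline G$ as a subset of a large flat torus $\T$ and extend $\rho$ and $v$ by zero. Unless a domain is indicated, integrals and the norms $\|\cdot\|_r$ refer to $(0,T)\times\T$. Define
\[
N(\lambda)=\lambda^p+\alpha\lambda^m,\qquad P(\lambda)=N(\lambda)/\lambda,\qquad N^*(y)=yP^{-1}(y).
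\]
Then $N^*(P(\lambda))=N(\lambda)$, $y\lambda\le N^*(y)+N(\lambda)$ and $|S_\alpha(A)|\le cP(|A|)$. Both $\Phi=N$ and $\Phi=N^*$ satisfy
\begin{equation}\label{hom}
\min(t^{m'},t^m)\,\Phi(y)\le\Phi(ty)\le\max(t^{m'},t^m)\,\Phi(y)\qquad(t,y\ge0).
\end{equation}
We use the norms
\[
\|f\|_X=\|f\|_p+\alpha^{1/m}\|f\|_m,\qquad
\|f\|_Y=\inf_{f=f_1+f_2}\big(\|f_1\|_{p'}+\alpha^{-1/m}\|f_2\|_{m'}\big),
\]
for which $\int|fh|\le\|f\|_Y\|h\|_X$. A sequence is bounded, or tends to zero, in $X$ exactly when $\int N(|f|)$ does. The same relation holds between $Y$ and $N^*$. These statements are uniform in $\alpha$, which may therefore vary along the sequence.

To estimate the momentum, write $\rho|v|=\rho^{1-\theta/2}(\rho|v|^2)^{\theta/2}|v|^{1-\theta}$. By the inequalities of Korn and Sobolev, the energy bounds this function in $L^{p/(1-\theta)}(0,T;L^b)$, where
\[
\frac1b=\frac{2-\theta}{2\gamma}+\frac\theta2+(1-\theta)\Big(\frac1p-\frac13\Big).
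\]
For $\theta=2-p$ the time exponent is $p'$, and $b>p'$ is equivalent to the condition on $\gamma$ in \eqref{range}. A slightly larger $\theta$ makes both exponents larger than $p'$. We can thus fix $q<p$ with $q'<3$ such that every $\alpha$-solution satisfies
\begin{equation}\label{apriori}
\operatorname*{ess\,sup}_t\int_G(\rho|v|^2+\pi)+\int\Big(N(|\nabla v|)+N^*(|S_\alpha(\nabla v)|)+\alpha|v|^{m+1}+|\rho v|^{q'}+g^p\Big)\le c,
\end{equation}
with $c$ independent of $\alpha$. Here $g=1+|v|+M(\nabla v)$, and $M$ is the maximal operator in space. We also fix an exponent $s$ with
\[
s\ge m+1,\qquad \frac1p+\frac1s\le\frac1q .
\]
Throughout, $\psi$ is a smooth nonincreasing function with $\psi=1$ on $[0,1]$ and $\psi=0$ on $[2,\infty)$. By $\eta_R$ we denote a standard even mollifier in space, supported in $B_R$.

\paragraph{The material derivative.}
For $h\in L^{p'}$ let $\Dt h=\partial_th+\Div(hv)-h\Div v$ in the sense of distributions. We need three facts.

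First, if $\Dt h\in L^1$ and $\beta\in C^1$ has a bounded gradient, then $\Dt\beta(h)=\nabla\beta(h)\Dt h$ by the commutator lemma of \cite{DL}. Here $h$ may be vector valued. By approximation we get the corresponding bound for Lipschitz $\beta$, and $|\Dt\max_jh_j|\le\max_j|\Dt h_j|$. In particular, $\Dt\beta(\pi)=-\gamma\pi\beta'(\pi)\Div v$ if $\beta$ is constant for large arguments.

Second, let $\RR$ be a Fourier multiplier with a smooth symbol which is homogeneous of degree zero. It is bounded on $X$ and $Y$, uniformly in $\alpha$. Calder\'on's theorem \cite{Ca} states that $\|[v_i,\RR]\partial_lh\|_q\le c\|\nabla v\|_p\|h\|_s$. With \eqref{apriori} it gives
\begin{equation}\label{cald}
\|\Dt\RR h\|_q\le c\big(\|\Dt h\|_q+\|h\|_s\big).
\end{equation}

Third, for a smooth kernel $k$ with small support,
\begin{equation}\label{conv}
\Dt(k*h)(x)=\int_\T(v(x)-v(y))\cdot\nabla k(x-y)\,h(y)\,dy+k*(\Dt h+h\Div v)(x).
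\end{equation}
Consequently
\begin{equation}\label{conv2}
\|\Dt(k*h)\|_q\le c\,\big\||k|+|x||\nabla k|\big\|_{L^1(\R^3)}\big(\|\Dt h\|_q+\|h\|_s\big).
\end{equation}
We also recall two standard inequalities: $|v(x)-v(y)|\le c|x-y|(g(x)+g(y))$, and the mean of $|v(x)-v|$ over $B_R(x)$ is at most $cR\,M(\nabla v)(x)$.

\section{Pressure decomposition}

In this section $(\rho,v)$ is an $\alpha$-solution, and all constants are independent of $\alpha$. We use only \eqref{apriori}, the continuity equation, and equation \eqref{stab} on compact subsets of $\Q$. All our bounds on the pressure come from the following lemma.

\begin{lemma}\label{virial}
Let $\mathcal K\subset\Q$ be compact and let $A\ge0$ be bounded and supported in $\mathcal K$. Let $\kappa(t,x,y)$ satisfy
\[
|\kappa|\le A(t,x),\qquad\big|\partial_t\kappa+v(x)\cdot\nabla_x\kappa+v(y)\cdot\nabla_y\kappa\big|\le A(t,x)\big(g(x)+g(y)\big).
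\]
Put $k=\eta_R(x-y)\kappa$ and $\vartheta(x)=\int_\T(k(x,y)-k(y,x))\,dy$. Then for all $R\le R_0(\mathcal K)$,
\[
\int_0^T\!\!\int_\T\!\int_\T k\,\big(\pi(x)-\pi(y)\big)\le\int|S_\alpha(\nabla v)|\,|\nabla^2\Delta^{-1}\vartheta|+c(\mathcal K)\,R\,\|A\|_s .
\]
\end{lemma}

\begin{proof}
For every $f$ we have $\int_\T\vartheta f=\int_\T\int_\T k\,(f(x)-f(y))$. So the left-hand side equals $\int\pi\vartheta$. By duality, $\phi=\nabla\Delta^{-1}\vartheta$ satisfies $\|\phi\|_s\le cR\|A\|_s$.

Let $\dot k=\partial_tk+\Div_x(kv(x))+\Div_y(kv(y))$, and form $\dot\vartheta$ from $\dot k$ as $\vartheta$ is formed from $k$. Then $\partial_t\vartheta+\Div(\vartheta v)=\dot\vartheta$ and
\[
|\dot k|\le cR^{-3}\one_{\{|x-y|\le R\}}A(x)\big(g(x)+g(y)\big).
\]
The same duality argument gives $\|\nabla\Delta^{-1}\dot\vartheta\|_q\le cR\|A\|_s\|g\|_p$. Since
\[
\Dt\phi_l=\partial_l\Delta^{-1}\dot\vartheta+\sum_i[v_i,\partial_i\partial_l\Delta^{-1}]\Div\phi,
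\]
Calder\'on's theorem yields $\|\Dt\phi\|_q\le cR\|A\|_s$.

Choose $\chi\in C_c^\infty(G;[0,1])$ equal to one on the $2R_0$-neighbourhood of the spatial projection of $\mathcal K$. The kernel of $\nabla\Delta^{-1}$ is smooth off the diagonal, so $|\phi(t)|\le cR\|A(t)\|_{L^1}$ on $\spt\nabla\chi$. As $\partial_t\phi\in L^q$ and $\nabla\phi\in L^r$ for all $r<\infty$, we may test \eqref{stab} with $\chi\phi$:
\[
\int\pi\vartheta=\int\Big(S_\alpha(\nabla v):\nabla(\chi\phi)+\alpha|v|^{m-1}v\cdot\chi\phi-\pi\,\phi\cdot\nabla\chi-\rho v\cdot\Dt(\chi\phi)\Big).
\]
By \eqref{apriori}, all terms other than $\int\chi S_\alpha(\nabla v):\nabla\phi$ are bounded by $cR\|A\|_s$.
\end{proof}

\begin{theorem}\label{cut}
Let $\Q'\Subset\Q$ be an open cylinder. There are $c,\delta,K_0>0$ with the following property. For every $K\ge K_0$ there are functions $\omega,\hat\omega$ with values in $[0,1]$ such that $\hat\omega=1$ on $\Q'\cap\{\omega>0\}$ and
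\begin{enumerate}
\item[(a)] $|\Dt\omega|+|\Dt\hat\omega|\le cg$;
\item[(b)] $\|(1-\omega)\one_{\Q'}\|_1+\|\one_{\Q'}\nabla\omega\|_X+\|\one_{\Q'}\pi\nabla\omega\|_1\le cK^{-\delta}$;
\item[(c)] $\displaystyle\int_{\{\hat\omega>0,\ \pi\ge k\}}N^*(\pi)\le c+c(K)k^{-\delta}$ for all $k\ge1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose $\chi_1,\chi_2\in C_c^\infty(\Q;[0,1])$ with $\chi_1=1$ on $\Q'$ and $\chi_2=1$ near $\spt\chi_1$. Take $R_0$ so small that Lemma \ref{virial} applies to $\spt\chi_2$ and that $\chi_2=1$ on the $R_0$-neighbourhood of $\spt\chi_1$. Fix $\Lambda$ with $\Lambda^{p-1}\ge4$ and $\Lambda\ge8\|\nabla\eta_1\|_{L^1}$. Define
\[
\lambda_j=\Lambda^jK,\qquad P_j=P(\lambda_j),\qquad b_j=1-\psi(2\pi/P_j)\qquad(j\ge-1),
\]
\[
R_j=\Lambda^{-j}R_0,\qquad d_j=\eta_{R_j}*b_{j-1}^2,\qquad\M_j=\max_{0\le i\le j}d_i\qquad(j\ge0).
\]
Thus $d_j$ measures the local volume fraction of high pressure at scale $R_j$. With $\M=\sup_j\M_j$ we set
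\[
\omega=\psi(32\M),\qquad\hat\omega=\chi_1\psi(16\M),\qquad a_j=\chi_2\,\psi(4\M_j)\,b_j,\qquad\mu_j=\int a_j^2 .
\]
We have $|\Dt b_j|\le c|\nabla v|$, so $|\Dt d_j|\le cg$ by \eqref{conv}. The same bound follows for $\M_j$, $\M$ and $a_j$, uniformly in $j$ and $K$. This proves (a). Since $\pi$ is bounded in $L^\infty(0,T;L^1)$, we have $d_0<\frac1{32}$ if $K_0$ is large.

\emph{The size of the level sets.} Apply Lemma \ref{virial} with $R=R_j$, $\kappa=a_j^2(x)(1-b_{j-1}^2(y))$ and $A=ca_j$. Where $\kappa\ne0$ we have $\pi(x)\ge P_j/2$, $\pi(y)\le P_{j-1}\le P_j/4$ and $d_j(x)\le\frac12$. Therefore
\begin{equation}\label{level}
\frac18P_j\mu_j\le\frac14\int\pi a_j^2\le\int|S_\alpha(\nabla v)|\,|\nabla^2\Delta^{-1}\vartheta|+cR_j\mu_j^{1/s}.
\end{equation}
Moreover $\|\nabla^2\Delta^{-1}\vartheta\|_r\le c\|a_j^2\|_r\le c\mu_j^{1/r}$ for $r\in\{s,s'\}$. Put $h_j=|S_\alpha(\nabla v)|/P_j$ and $e_j=\int\min(h_j^s,h_j^{s'})$. Distinguishing between $h_j\le1$ and $h_j>1$, we bound the viscous term in \eqref{level} by
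\[
cP_j\big(e_j^{1/s}\mu_j^{1/s'}+e_j^{1/s'}\mu_j^{1/s}\big)\le\tfrac1{16}P_j\mu_j+cP_je_j .
\]
The $h_j$ decrease at least geometrically in $j$. So \eqref{hom} gives
\[
\sum_jN(\lambda_j)e_j\le\int N^*(|S_\alpha(\nabla v)|)\sum_j\min\big(h_j^{s-m},h_j^{s'-m'}\big)\le c .
\]
Let $x_j=N(\lambda_j)\mu_j$. We multiply \eqref{level} by $\lambda_j$ and use $\lambda_jR_j=KR_0$ and $\mu_j\le\lambda_j^{-p}x_j$. This gives
\[
x_j\le cN(\lambda_j)e_j+cK\lambda_j^{-p/s}x_j^{1/s}.
\]
Young's inequality and summation yield, with $\delta_0=\frac{p-1}{s-1}$,
\begin{equation}\label{sum}
\sum_{j\ge J}x_j\le c+cK^{1-\delta_0}\Lambda^{-\delta_0J}\qquad(J\ge0).
\end{equation}
On $\{\hat\omega>0,\ \pi\ge P_j\}$ we have $a_j=1$. Hence the integral of $N^*(\pi)$ over $\{\hat\omega>0,\ \pi\ge P_J\}$ is at most $c\sum_{j\ge J}x_j$. Since $P_J\le2\lambda_J^{m-1}$, this proves (c).

\emph{The capacity of the removed set.} For $j\ge1$ let
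\[
U_j=\Q'\cap\{d_j\ge\tfrac1{32},\ \M_{j-1}\le\tfrac1{16}\}.
\]
By the choice of $\Lambda$, the function $\M_{j-1}$ changes by at most $\frac18$ over a distance $R_j$. For $(t,x)\in U_j$ we thus have $a_{j-1}=b_{j-1}$ on $B_{R_j}(x)$, and so $\eta_{R_j}*a_{j-1}^2\ge\frac1{32}$ on $U_j$. It follows that $|U_j|\le32\mu_{j-1}$.

The sets $U_j$ cover $\Q'\cap\{\omega<1\}$. On $\Q'$ we also have $|\nabla\psi(32\M_J)|\le c\max_jR_j^{-1}\one_{U_j}$ for every $J$. Letting $J\to\infty$ and using \eqref{sum}, we find
\[
N(K)\,|\Q'\cap\{\omega<1\}|+\int_{\Q'}N(K|\nabla\omega|)\le c\sum_jx_j\le cK^{1-\delta_0}.
\]
This bounds the first two terms in (b). It also shows that the integral of $N^*(\pi)$ over $\Q'\cap\{0<\omega<1\}$ is at most $cK^{1-\delta_0}$: use $N^*(\pi)\le N(K)$ where $\pi<P_0$, and \eqref{sum} elsewhere. The third term in (b) is now bounded by means of $\pi|\nabla\omega|\le K^{-1}\big(N^*(\pi)+N(K|\nabla\omega|)\big)$.
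\end{proof}

\begin{corollary}\label{osc}\leavevmode
\begin{enumerate}
\item[(a)] The pressures of $\alpha$-solutions are equi-integrable on compact subsets of $\Q$.
\item[(b)] Let $\chi\in C_c^\infty(\Q;[0,1])$, $k>0$ and $\pi\wedge k=\min(\pi,k)$. For small $R$,
\[
\int\chi\,\big|\pi\wedge k-\eta_R*(\pi\wedge k)\big|^{p'}\le c_0+c(k,\chi)\big(R+\alpha^{1/m}\big),
\]
where $c_0$ depends neither on $k$ nor on $\chi$.
\end{enumerate}
\end{corollary}

\begin{proof}
Inequality \eqref{level} with $j=0$ bounds the integral of $\pi$ over $\Q'\cap\{\pi\ge2K^{m-1}\}$ by $c\mu_0^{1/s}$. As $\mu_0\le cK^{1-p}$, this gives (a).

For (b) put $\Xi=\pi(x)\wedge k-\pi(y)\wedge k$, and apply Lemma \ref{virial} with $\kappa=\chi(t,x)|\Xi|^{p'-2}\Xi$ and $A=c(k,\chi)\one_{\spt\chi}$. The left-hand side is at least $I=\iiint\chi\,\eta_R(x-y)|\Xi|^{p'}$. By Jensen's inequality $\|\vartheta\|_p^p\le cI$, and clearly $|\vartheta|\le c(k)$. Thus
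\[
I\le c\|S(\nabla v)\|_{p'}I^{1/p}+c(k,\chi)(\alpha^{1/m}+R).
\]
Young's inequality and one more application of Jensen's inequality finish the proof.
\end{proof}

For the rest of this section we consider a sequence of $\alpha_n$-solutions with $\alpha_n\to0$, and we fix $\Q'$ and $K$. The symbols $N,P,X,Y,\Dt$ then depend on $n$. We write $S_n=S_{\alpha_n}$ and, for $\lambda\ge1$,
\[
\int_\lambda f=N(\lambda)\int f,\qquad|E|_\lambda=N(\lambda)|E|,\qquad\|f\|_{r,\lambda}^r=\int_\lambda|f|^r .
\]

\begin{definition}\label{slowdef}
A sequence $(f_n)$ is a \emph{strain} if it is bounded in $X$; then we put $f_n^\lambda=f_n/\lambda$. It is a \emph{stress} if it is bounded in $Y$; then we put $f_n^\lambda=f_n/P(\lambda)$. In either case it is called \emph{slow} if there are $c,\delta>0$ such that for all $n$ and all $\lambda\ge1$ there is $h\in L^s$ with
\begin{equation}\label{slow}
\|\Dt h\|_q+\int_\lambda\min\big(1,|f_n^\lambda-h|^s\big)\le c\lambda^{-\delta}.
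\end{equation}
\end{definition}

\begin{lemma}\label{alg}\leavevmode
\begin{enumerate}
\item[(a)] $(\hat\omega_n\pi_n)$ is a slow stress.
\item[(b)] Slow strains form a vector space which is invariant under the multipliers $\RR$. So do slow stresses.
\item[(c)] $S_n$ maps slow strains to slow stresses. The map $J_n(A)=P^{-1}(|A|)A/|A|$ sends slow stresses to slow strains. For any numbers $k_n\ge0$, the map $y\mapsto(y-k_n)_+$ preserves scalar slow stresses.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $n$. By \eqref{hom}, strains and stresses satisfy $\int_\lambda\min(|f^\lambda|^{m'},|f^\lambda|^m)\le c$. For $\Lambda\ge1$ this implies
\begin{equation}\label{tails}
\begin{gathered}
|\{|f^\lambda|\ge\Lambda\}|_\lambda+\int_\lambda|f^\lambda|^s\one_{\{|f^\lambda|\le1/\Lambda\}}\le\frac c\Lambda,\\
|\{|f^\lambda|\ge1/\Lambda\}|_\lambda\le c\Lambda^m,\qquad\int_\lambda|f^\lambda|^{s'}\one_{\{|f^\lambda|\ge\Lambda\}}\le c\Lambda^{s'-m'}.
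\end{gathered}
\end{equation}
For bounded $\lambda$ one can take $h=0$ in \eqref{slow}, so let $\lambda$ be large. Below, $\Lambda=\lambda^\kappa$ with a small $\kappa>0$ which is chosen last. We write $\chi_\Lambda(a)=\psi(|a|/\Lambda)(1-\psi(\Lambda|a|))$.

(a) By Theorem \ref{cut}(c), the bounds \eqref{tails} hold for $f=\pi\one_{\{\hat\omega>0\}}$. Take $h=\hat\omega\,y\,\chi_\Lambda(y)$ with $y=\pi/P(\lambda)$. The second term in \eqref{slow} is then at most $c/\Lambda$. Moreover $|\Dt h|\le c\Lambda g\one_{\{f^\lambda\ge1/\Lambda\}}$, so $\|\Dt h\|_q\le c\Lambda(\Lambda^m\lambda^{-p})^{1/s}$.

(b) Linearity is clear. Let $t_\Lambda$ be a smooth $1$-Lipschitz radial truncation which is the identity on $B_\Lambda$ and is bounded by $2\Lambda$. With $h$ from \eqref{slow} we have
\[
\|f^\lambda-t_\Lambda(f^\lambda)\|_{s',\lambda}^{s'}\le c\Lambda^{s'-m'},\qquad
\|t_\Lambda(f^\lambda)-t_\Lambda(h)\|_{s,\lambda}^s\le c\Lambda^s\lambda^{-\delta},\qquad
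\|t_\Lambda(h)\|_{s,\lambda}\le c\Lambda .
\]
Take $\tilde h=\RR\,t_\Lambda(h)$. Since $\min(1,|a+b|^s)\le c(|a|^{s'}+|b|^s)$, the first two bounds control $\int_\lambda\min(1,|\RR f^\lambda-\tilde h|^s)$. By \eqref{cald} and the third bound, $\|\Dt\tilde h\|_q\le c\lambda^{-\delta}+c\Lambda\lambda^{-p/s}$.

(c) In each case the image $\tilde f$ of $f$ is bounded in the required space, and $\tilde f^\lambda=\beta(f^\lambda)$ for a map $\beta$ depending on $n$ and $\lambda$. We have $\beta(0)=0$ and, uniformly in $n$ and $\lambda$,
\[
|\beta(a)-\beta(b)|\le c(1+|a|+|b|)^m|a-b|^{1/m}.
\]
This follows from \eqref{S} and from $p-1\le\lambda P'(\lambda)/P(\lambda)\le m-1$.

Let $\beta_1=\chi_\Lambda\beta$. Applying \eqref{tails} to $f$ and to $\tilde f$ gives
\[
\int_\lambda\min\big(1,|\beta(f^\lambda)-\beta_1(f^\lambda)|^s\big)\le c\Lambda^{-1/m}.
\]
The map $\beta_1$ is globally $\frac1m$-H\"older with constant $c\Lambda^{m+2}$. Let $\beta_2$ be its mollification at scale $\Lambda^{-l}$, where $l\ge2$, and take $\tilde h=\beta_2(h)$. Then $\|\Dt\tilde h\|_q\le c\Lambda^{m+2+l}\lambda^{-\delta}$.

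By \eqref{slow} we have $|\{|f^\lambda-h|\ge\Lambda^{-l}\}|_\lambda\le c\Lambda^{ls}\lambda^{-\delta}$. Outside this set, $|\beta_1(f^\lambda)-\tilde h|\le c\Lambda^{m+2-l/m}$, and the difference vanishes unless $|f^\lambda|\ge1/(2\Lambda)$. That region therefore contributes at most $c\Lambda^{m+s(m+2-l/m)}$ to the integral in \eqref{slow}. It remains to choose first $l$ large and then $\kappa$ small.
\end{proof}

\begin{theorem}\label{dec}
Let $\theta>0$. Along a subsequence there are numbers $k_n\to\infty$ and fields $W_n,\tau_n,w_n,\zeta_n$ with the following properties.
\begin{enumerate}
\item[(a)] For $\pi_n^o=(\hat\omega_n\pi_n)\wedge k_n$ the sequence $(\pi_n^o)^{p'}$ is equi-integrable, and
\[
\hat\omega_n\pi_nI=\pi_n^oI+S_n(W_n)-\tau_n .
\]
\item[(b)] $W_n\to0$ in measure, and $\|W_n\|_X\le c$ with $c$ independent of $K$ and $\theta$. Moreover
\[
\Big|\int\tau_n:\nabla\phi\Big|\le\theta\|\nabla\phi\|_X\qquad\text{for all }\phi\in L^m(0,T;W^{1,m}(\T)).
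\]
\item[(c)] $\nabla w_n\in L^m$, $0\le\zeta_n\le1$, $\zeta_n\to1$ in measure, and
\[
\|w_n\|_X+\|\zeta_n(\nabla w_n-W_n)\|_X+\|\nabla\zeta_n\|_X+\|\Dt w_n\|_q+\|\Dt\zeta_n\|_q\to0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Oscillation and concentration.} This splitting is classical; compare \cite{FMP}. Along a subsequence, $I_k=\lim_n\int((\hat\omega_n\pi_n)\wedge k)^{p'}$ exists for all $k\in\mathbb N$. Since $N^*(y)\to y^{p'}$ locally uniformly, Theorem \ref{cut}(c) shows that $I_\infty=\sup_kI_k$ is finite. Let $k_n\to\infty$ so slowly that $\int(\pi_n^o)^{p'}\to I_\infty$. Then
\[
\lim_n\int\big((\pi_n^o)^{p'}-k^{p'}\big)_+=I_\infty-I_k,
\]
which gives the equi-integrability. The remainder $\pi_n^c=(\hat\omega_n\pi_n-k_n)_+$ is a slow stress and tends to zero in measure. By Theorem \ref{cut}(c), $\limsup_n\int N^*(\pi_n^c)\le c$ with $c$ independent of $K$.

\emph{Construction of $W_n$.} Let $\RR=\nabla\Delta^{-1}\Div$ be the projection of matrix fields onto gradients. Let $\mathcal V$ be the vector space of all slow strains $(W_n)$ with $\RR W_n=W_n$ and $W_n\to0$ in measure. Consider
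\[
\mathcal I_n(W)=\int\big(F_{\alpha_n}(W)-\pi_n^c\tr W\big),\qquad\mathcal I_*=\inf_{(W_n)\in\mathcal V}\ \liminf_n\mathcal I_n(W_n).
\]
For large $n$, the inequalities of Korn and Young give $\mathcal I_n(W)\ge c^{-1}\int N(|W|)-c$ for all gradients $W$. Hence $-c\le\mathcal I_*\le0$.

Given $\beta\in(0,1)$, choose $(W_n)\in\mathcal V$ and a subsequence along which $\mathcal I_n(W_n)\le\mathcal I_*+\beta^2$. Along it, $\|W_n\|_X\le c$ for large $n$. Set
\[
\tau_n=S_n(W_n)-\pi_n^cI,\qquad W_n'=\RR J_n(\RR\tau_n).
\]
The identity in (a) then holds. By Lemma \ref{alg} we have $(W_n')\in\mathcal V$. Here convergence to zero in measure is preserved by $\RR$, because for strains and stresses it implies convergence in $L^{s'}$.

Along the subsequence $\|W'_n\|_X\le c$, and $\int\tau_n:W_n'=\int N^*(|\RR\tau_n|)$. So \eqref{S} gives
\[
\mathcal I_n(W_n-\beta W_n')\le\mathcal I_n(W_n)-\beta\int N^*(|\RR\tau_n|)+c\beta^p .
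\]
The lower limit of the left-hand side is at least $\mathcal I_*$. Thus $\limsup_n\int N^*(|\RR\tau_n|)\le c\beta^{p-1}$ along the subsequence. As $\int\tau_n:\nabla\phi=\int\RR\tau_n:\nabla\phi$, a small $\beta$ gives (b).

\emph{Construction of $w_n$ and $\zeta_n$.} Let $\chi(a)=a\,(\psi(|a|)-\psi(2|a|))$. Sums and products over $\lambda$ run through the powers of two between two numbers $\underline\lambda_n<\overline\lambda_n$. Since $W_n\to0$ in measure, we can choose $\underline\lambda_n\to\infty$ slowly and $\overline\lambda_n$ large so that
\[
\Big\|W_n-\sum_\lambda\lambda\,\chi(W_n/\lambda)\Big\|_X\to0 .
\]
Let $h$ be as in \eqref{slow} for $W_n$ and $\lambda$, where we may assume $\delta\le1/s$. Put $f_\lambda=\chi(h)$. Both $f_\lambda$ and $\chi(W_n/\lambda)$ are bounded and vanish outside a set $E$ with $|E|_\lambda\le c$. Note that
\begin{equation}\label{Xl}
\|\lambda f\|_X\le\|f\|_{p,\lambda}+\|f\|_{m,\lambda}.
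\end{equation}
H\"older's inequality therefore gives $\|\lambda f_\lambda-\lambda\chi(W_n/\lambda)\|_X\le c\lambda^{-\delta/s}$. For $e_\lambda=\RR f_\lambda$ we conclude, using also \eqref{cald}, that
\begin{equation}\label{layers}
\Big\|W_n-\sum_\lambda\lambda e_\lambda\Big\|_X\to0,\qquad\|e_\lambda\|_{r,\lambda}\le c(r)\quad(1<r<\infty),\qquad\|\Dt e_\lambda\|_q+\|e_\lambda\|_s\le c\lambda^{-\delta}.
\end{equation}

We split $e_\lambda$ at the scale $R=\lambda^{-1+\delta/2}$. Write $e_\lambda=\nabla y_\lambda$ and define
\[
w_\lambda=\lambda(y_\lambda-\eta_R*y_\lambda),\qquad\ell_\lambda=\eta_R*e_\lambda,\qquad\zeta_\lambda=\psi(\lambda^{\delta/4}|\ell_\lambda|).
\]
Then $\nabla w_\lambda=\lambda e_\lambda-\lambda\ell_\lambda$. Since $\partial_r\eta_r=-\Div(r^{-1}x\,\eta_r)$, we also have
\[
w_\lambda=\lambda\sum_i\int_0^R(r^{-1}x_i\,\eta_r)*\partial_iy_\lambda\,dr .
\]
From \eqref{conv2}, \eqref{Xl} and \eqref{layers} we obtain
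\begin{gather*}
\|w_\lambda\|_X\le cR,\qquad\|\Dt w_\lambda\|_q\le c\lambda R\lambda^{-\delta}=c\lambda^{-\delta/2},\qquad\|\Dt\zeta_\lambda\|_q\le c\lambda^{-3\delta/4},\\
\|\nabla\zeta_\lambda\|_X\le c\lambda^{\delta/4}(\lambda R)^{-1}=c\lambda^{-\delta/4},\qquad|\{\zeta_\lambda<1\}|\le c\lambda^{\delta/2-p}.
\end{gather*}
Finally, $|\zeta_\lambda\ell_\lambda|\le2\lambda^{-\delta/4}$ and $\|\ell_\lambda\|_{m',\lambda}\le c$. Since $m'<p$, interpolation and \eqref{Xl} bound $\|\lambda\zeta_\lambda\ell_\lambda\|_X$ by a negative power of $\lambda$.

All these bounds are summable over dyadic $\lambda$, and $\underline\lambda_n\to\infty$. So $w_n=\sum_\lambda w_\lambda$ and $\zeta_n=\prod_\lambda\zeta_\lambda$ satisfy (c).
\end{proof}

\section{The approximated system}

We begin with a criterion for strong convergence, which is used both here and in Section 5. Let $(r,\Sigma)$ stand for $(p,S)$, or for $(m,S_\alpha)$ with fixed $\alpha$. Consider a sequence with $\rho_n\ge0$ and
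\begin{equation}\label{weak}
\begin{gathered}
v_n\rightharpoonup v\ \text{ in }L^r(0,T;W_0^{1,r}(G)),\qquad\rho_n\to\rho\ \text{ in }C_w([0,T];L^\gamma(G)),\\
\rho_nv_n\to\rho v\ \text{ in }C_w([0,T];L^{\frac{2\gamma}{\gamma+1}}(G)).
\end{gathered}
\end{equation}
A subsequence of $(\rho_n,v_n,\nabla v_n)$ generates a Young measure \cite{Ba}. We call its variables $(\varrho,\xi,Z)$ and write $\av\cdot$ for the average. Equi-integrable compositions converge weakly to their averages, and nonnegative ones obey Fatou's inequality. Both statements persist if the integrand also depends continuously on sequences which converge in measure. Put $\Pi=\av{\varrho^\gamma}$ and
\begin{gather*}
\mathcal A=\av{\Sigma(Z):(Z-\nabla v)}=\av{(\Sigma(Z)-\Sigma(\nabla v)):(Z-\nabla v)}\ge0,\\
\mathcal C=\av{(\varrho^\gamma-\Pi)\tr(Z-\nabla v)},\qquad\mathcal J=\av{\Sigma(Z)(\xi-v)}.
\end{gather*}

\begin{lemma}\label{dich}
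At a.e.\ point with $\rho=0$ the Young measure is concentrated on $\{\varrho=0\}$. At a.e.\ point with $\rho>0$ it is concentrated on $\{\xi=v\}$.
\end{lemma}

\begin{proof}
The first claim is clear. The embedding $L^{3/2}\subset W^{-1,p'}$ is compact, so $\rho_n$ and $\rho_nv_n$ converge in $C([0,T];W^{-1,p'})$. For every $k$ we get
\[
\int\rho\,\av{|\xi|^2\wedge k}=\lim_n\int\rho_n(|v_n|^2\wedge k)\le\lim_n\int\rho_n|v_n|^2=\int\rho|v|^2 .
\]
As $\av\xi=v$, it follows that $\rho\,\av{|\xi-v|^2}=0$.
\end{proof}

Let $Q_k(\varrho)$ equal $\varrho^\gamma$ on $[0,k]$ and be continued as an affine $C^1$ function. It is convex, and $\varrho Q_k'-Q_k=(\gamma-1)(\varrho\wedge k)^\gamma$.

\begin{lemma}\label{crit}
Assume \eqref{weak}, let $(\rho,v)$ satisfy Definition \ref{def}(b), and suppose that
\begin{enumerate}
\item[(i)] $\av{|\varrho^\gamma-\Pi|^{r'}}\in L^1(\Q)$;
\item[(ii)] for every $k$, weakly in $[0,T)\times\R^3$ and with initial value $Q_k(\rho_0)$,
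\[
\partial_t\av{Q_k}+\Div\av{Q_k\,\xi}+(\gamma-1)\av{(\varrho\wedge k)^\gamma\tr Z}\le0;
\]
\item[(iii)] $\int\big((\mathcal A-\mathcal C)\varphi+\mathcal J\cdot\nabla\varphi\big)\le0$ for all $0\le\varphi\in C_c^\infty(\Q)$.
\end{enumerate}
Then $(\rho_n,v_n,\nabla v_n)\to(\rho,v,\nabla v)$ in measure.
\end{lemma}

\begin{proof}
\emph{The sign of $\mathcal C$.} By (i) we have $\mathcal C\in L^1(\Q)$. Let $V=\av{|\xi-v|^r}^{1/r}$ and $U=\av{|\Sigma(Z)|^{r'}}^{1/r'}\in L^{r'}$, so that $|\mathcal J|\le UV$. For $\beta\in C^1$ with bounded gradient we have
\[
\nabla\av{\beta(\xi-v)}=\av{(Z-\nabla v)^T\nabla\beta(\xi-v)}.
\]
By approximation this extends to $\beta=|\cdot|^r$. Hence $|\nabla V|\le\av{|Z-\nabla v|^r}^{1/r}$ and $V\in L^r(0,T;W_0^{1,r}(G))$.

By Hardy's inequality, $\mathcal J/\operatorname{dist}(\cdot,\partial G)$ is integrable. So (iii) extends to nonnegative test functions which do not vanish on $\partial G$. They need only be bounded and measurable in time. The choice $\varphi=1$ gives
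\begin{equation}\label{AC}
\int\mathcal A\le\int\mathcal C .
\end{equation}

Next take $\varphi\chi_R$ in (iii), where $\chi_R=\eta_R*\psi(V/\delta)$. We have $(V(x)-2\delta)_+\,\psi(V(y)/\delta)\le|V(x)-V(y)|$, and therefore $V|\nabla\chi_R|\le cM(\nabla V)$. Dominated convergence allows $R\to0$, and we find
\[
\int(\mathcal A-\mathcal C)\,\varphi\,\psi(V/\delta)\le c(\varphi)\int_{\{0<V\le2\delta\}}U\,(|\nabla V|+\delta).
\]
The right-hand side vanishes as $\delta\to0$. Thus $\mathcal C\ge\mathcal A\ge0$ on $\{V=0\}$. Elsewhere $\mathcal C=0$ by Lemma \ref{dich}. So $\mathcal C\ge0$ a.e.

\emph{The density.} Put $y_k=\av{Q_k}$, $\Pi_k=\av{(\varrho\wedge k)^\gamma}$ and $\mathcal C_k=\av{(\varrho\wedge k)^\gamma\tr(Z-\nabla v)}$. By Lemma \ref{dich}, (ii) reads
\[
\partial_ty_k+\Div(y_kv)+(\gamma-1)(\Pi_k\Div v+\mathcal C_k)\le0 .
\]
Since $y_k\in L^\gamma$ and $\gamma\ge r'$, the commutator lemma of \cite{DL} allows us to renormalize with the increasing function $\beta(y)=(y+e)^{1/\gamma}-e^{1/\gamma}$, where $e>0$. As $\beta(Q_k(\rho_0))\le\rho_0$, we get for a.e.\ $t$
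\[
\int_G\beta(y_k(t))\le\int_G\rho_0+\int_0^t\!\!\int_G\Big(\big[\beta(y_k)-\beta'(y_k)(y_k+(\gamma-1)\Pi_k)\big]\Div v-(\gamma-1)\beta'(y_k)\,\mathcal C_k\Big).
\]
We have $\Pi_k\le y_k\le\Pi$, so the square bracket is bounded by $c\Pi^{1/\gamma}\in L^\gamma$. As $k\to\infty$ it tends to $e(\Pi+e)^{1/\gamma-1}-e^{1/\gamma}$, whose modulus is at most $e^{1/\gamma}$. Further, $\mathcal C_k\to\mathcal C\ge0$, with the integrable majorant $\av{|\varrho^\gamma-\Pi|\,|\tr(Z-\nabla v)|}$. Letting $k\to\infty$ and then $e\to0$, we arrive at
\[
\int_G\av{\varrho^\gamma}^{1/\gamma}(t)\le\int_G\rho_0=\int_G\av\varrho(t).
\]
By strict convexity the Young measure is concentrated on $\{\varrho=\rho\}$.

\emph{The velocity.} Now $\mathcal C=0$, and \eqref{AC} gives $\mathcal A=0$. By strict monotonicity $\ep(v_n)\to\ep(v)$ in measure, and hence in $L^{3/2}$. Korn's inequality completes the proof.
\end{proof}

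We shall use the regularization of Landes \cite{Lan}, defined by
\begin{equation}\label{landes}
h\,\partial_tz_h+z_h=v,\qquad z_h(0)=0 .
\end{equation}
It belongs to $W^{1,r}(0,T;W_0^{1,r}(G))$. As $h\to0$ it converges to $v$ in $L^r(0,T;W_0^{1,r}(G))$, and also in $L^{m+1}(\Q)$ if $v$ lies in that space.

\begin{theorem}\label{approx}
Let $\partial G$ be smooth and $0<\alpha\le1$. Then there is an $\alpha$-solution for all data satisfying \eqref{data}.
\end{theorem}

\begin{proof}
For $\nu\in(0,1)$ we consider the system
\begin{equation}\label{nu}
\begin{gathered}
\partial_t\rho+\Div j=0,\qquad j=\rho v-\nu\nabla\rho,\\
\partial_t(\rho v)+\Div(v\otimes j)+\alpha|v|^{m-1}v=\Div\sigma,\qquad\sigma=S_\alpha(\nabla v)-\pi I,
\end{gathered}
\end{equation}
with the homogeneous Neumann condition for $\rho$. We take smooth data $\rho_0^\nu>0$, constant near $\partial G$, and $v_0^\nu\in C_c^\infty(G)$. They are chosen so that $\rho_0^\nu\to\rho_0$ in $L^\gamma$ and $\sqrt{\rho_0^\nu}\,v_0^\nu\to\sqrt{\rho_0}\,v_0$ in $L^2$.

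\emph{Galerkin approximation.} We solve the first equation exactly. The second is projected onto increasing finite dimensional subspaces of $C_c^\infty(G)^3$ which contain $v_0^\nu$ and whose union is dense in $W_0^{1,m}$. This is the construction of \cite[Chapter 7]{Fe} and \cite[Chapter 7]{NS}. Since $S_\alpha$ is continuous, Schauder's theorem gives local solutions. They are global because
\[
\frac{d}{dt}\int_G\Big(\frac{\rho|v|^2}2+\frac{\rho^\gamma}{\gamma-1}\Big)+\int_G\Big(S_\alpha(\nabla v):\nabla v+\alpha|v|^{m+1}+\nu\gamma\rho^{\gamma-2}|\nabla\rho|^2\Big)=0 .
\]
Testing the first equation with $\rho$ gives $\nu\|\nabla\rho\|_{L^2(\Q)}^2\le c+\int\rho^2|\Div v|\le c$. So $j$ is bounded in $L^2$ and $v\otimes j$ in $L^{m'}$. These bounds are uniform in $\nu$ and in the dimension.

We pass to the limit twice, first in the dimension and then in $\nu$, and use the index $n$ both times. The bounds and the equations give \eqref{weak} with $r=m$. For $u_n=v_n-z$ and $\varphi\ge0$ we use the identity
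\begin{equation}\label{rel}
\begin{split}
\int\Big(\sigma_n:\nabla(\varphi u_n)+\alpha\varphi|v_n|^{m-1}v_n\cdot u_n\Big)
={}&\int\frac{|u_n|^2}2(\rho_n\partial_t\varphi+j_n\cdot\nabla\varphi)\\
&-\int\varphi\,u_n\cdot\big(\rho_n\partial_tz+(\nabla z)j_n\big).
\end{split}
\end{equation}
For the Galerkin solutions it holds if $\varphi\in C_c^\infty(0,T)$ and $z$ is $C^1$ in time with values in a fixed Galerkin space. For solutions of \eqref{nu} it holds for all $\varphi\in C_c^\infty(\Q)$ and smooth $z$, by Lemma \ref{chain}.

In both limits $v_n\otimes j_n\rightharpoonup v\otimes j$. In the first this follows from $v\otimes\nabla\rho=\nabla(\rho v)-\rho\nabla v$, since $\rho_n$ converges strongly by the Aubin--Lions lemma. In the second, $\nu\nabla\rho_n\to0$ in $L^2$ and $j=\rho v$. Together with Lemma \ref{dich}, this shows that the right-hand side of \eqref{rel} converges to the same expression formed with $(\rho,v,j)$.

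By density we may then insert $z=z_h$. Because $(v-z_h)\cdot\partial_tz_h\ge0$, the upper limit of the right-hand side as $h\to0$ is nonpositive. On the left, $\sigma_nu_n$ is equi-integrable thanks to the bound on $v_n$ in $L^{m+1}$. The pressure part of this flux vanishes in the limit by Lemma \ref{dich}. The damping term contributes a nonnegative amount, by monotonicity. Fatou's inequality leaves us with
\begin{equation}\label{rel2}
\int(\varphi\mathcal A+\mathcal J\cdot\nabla\varphi)\le\limsup_n\int\varphi\,\pi_n\Div(v_n-v).
\end{equation}

\emph{The limit in the dimension.} For fixed $\nu$, the function $\rho_n^{\gamma/2}$ is bounded in $L^\infty(0,T;L^2)\cap L^2(0,T;W^{1,2})$. So $\pi_n$ is bounded in $L^{5/3}$ and converges strongly in $L^{m'}$. Then \eqref{rel2} gives $\mathcal A=0$, and $v_n$ and $\nabla v_n$ converge in measure. The limit solves \eqref{nu} and inherits the bounds and the energy inequality.

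\emph{The limit $\nu\to0$.} Let $\mathcal B$ be the Bogovski\u\i{} operator, a right inverse of the divergence. It maps functions in $L^b(G)$ with mean zero boundedly into $W_0^{1,b}(G)$ for $1<b<\infty$. It also satisfies $\|\mathcal B\Div j\|_{L^2}\le c\|j\|_{L^2}$ if $j$ has zero normal trace \cite[Section 3.3]{NS}.

Test \eqref{nu} with $\phi=\mathcal B(\rho-(\rho)_G)$, where $(\rho)_G$ is the mean value. We have $\|\phi\|_\infty+\|\partial_t\phi\|_2\le c$ and $\|\nabla\phi\|_m\le c\|\rho\|_m$. Since $m=\gamma+1$, we get $\|\rho\|_m^m\le c(1+\|\rho\|_m)$. Hence $\pi_n$ is bounded in $L^{m'}(\Q)$, which gives (i) of Lemma \ref{crit}. Condition (ii) follows by renormalizing the first equation of \eqref{nu} with the convex function $Q_k$.

To obtain (iii), renormalize with the convex function $Q_l-Q_k$, where $l>k$, and let $l\to\infty$. This gives
\[
(\gamma-1)\int\varphi\,(\pi_n-k^\gamma)_+\Div v_n\le\int\big(\pi_n-Q_k(\rho_n)\big)\big(\partial_t\varphi+v_n\cdot\nabla\varphi+\nu\Delta\varphi\big).
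\]
The right-hand side tends to zero as $k\to\infty$, uniformly in $n$, because $\pi_n(1+|v_n|)$ is equi-integrable. Hence the right-hand side of \eqref{rel2} is at most $\int\varphi\,\mathcal C$.

Lemma \ref{crit} now identifies all nonlinear terms. The energy inequality follows from Fatou's lemma.
\end{proof}

\section{Non-stationary flows}

This section contains the proof of Theorem \ref{main}. We let $\alpha\to0$ and verify the hypotheses of Lemma \ref{crit} for $(r,\Sigma)=(p,S)$.

\medskip
\noindent\textbf{Step 1: a priori estimates and weak convergence}

\noindent Exhaust $G$ by smooth domains $G_n\Subset G$ and put $\alpha_n=1/n$. Theorem \ref{approx} provides $\alpha_n$-solutions $(\rho_n,v_n)$ on $G_n$ with the restricted data. We extend them by zero. They satisfy \eqref{apriori} uniformly, and Section 3 applies on every compact subset of $\Q$ once $n$ is large.

Along a subsequence we have \eqref{weak} and a Young measure. The limit satisfies Definition \ref{def}(b). By \eqref{apriori},
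\begin{equation}\label{vanish}
\alpha_n|\nabla v_n|^{m-1}+\alpha_n|v_n|^m\to0\quad\text{in }L^1 .
\end{equation}
The further subsequences taken below do not change the Young measure.

\medskip
\noindent\textbf{Step 2: oscillations of the density}

\noindent The renormalized continuity equation for $Q_k(\rho_n)$ gives condition (ii) of Lemma \ref{crit}. The one for $\pi_n\wedge k$ shows that $\eta_R*(\pi_n\wedge k)\to\eta_R*\av{\varrho^\gamma\wedge k}$ uniformly, for fixed $R$.

In Corollary \ref{osc}(b) we now let $n\to\infty$, $R\to0$, $k\to\infty$ and $\chi\uparrow1$, in this order. The result is $\int\av{|\varrho^\gamma-\Pi|^{p'}}\le c_0$, which is condition (i).

\medskip
\noindent\textbf{Step 3: monotonicity and $L^\infty$-truncation}

\noindent It remains to prove (iii). Fix $\varphi\in C_c^\infty(\Q;[0,1])$ and an open cylinder $\Q'\Subset\Q$ containing its support. Constants may depend on both. We use the truncation of \cite{Br}, normalized by the number $L$ of levels:
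\[
\Psi(y)=\frac1L\sum_{l=1}^L\psi(2^{-l}y),\qquad H(\xi)=\int_0^{|\xi|}\Psi(y)\,y\,dy,\qquad\Gamma(\xi)=\nabla H(\xi)=\Psi(|\xi|)\,\xi .
\]
The functions $H$ and $\Gamma$ are bounded by $c(L)$. The derivatives of the summands of $\Psi$ have essentially disjoint supports, so
\begin{equation}\label{Gamma}
|\nabla\Gamma(\xi)-\Psi(|\xi|)I|\le\frac cL,\qquad\nabla\Gamma(0)=I .
\end{equation}

Fix $K\ge K_0$ and $\theta>0$, and take the functions given by Theorems \ref{cut} and \ref{dec}. On $\Q'$ the sequence $\nabla\omega_n$ is bounded in $L^p$, and $\partial_t\omega_n$ is bounded in $L^p(0,T;W^{-1,p})$. By the Aubin--Lions lemma we may assume that $\omega_n\to\omega$ a.e.\ on $\Q'$, where $\|1-\omega\|_{L^1(\Q')}\le cK^{-\delta}$.

For a smooth field $z$, Lemma \ref{dich} gives
\[
\lim_n\int\rho_n\big[\Gamma(v_n-w_n-z)\cdot\partial_tz\big]_-=\int\rho\,\big[\Gamma(v-z)\cdot\partial_tz\big]_- ,
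\]
where $[\,\cdot\,]_-$ is the negative part. The right-hand side is continuous in $z\in W^{1,p}(0,T;W_0^{1,p})$. By \eqref{landes} it vanishes for $z=z_h$. A diagonal argument therefore yields smooth fields $z_n$ with
\begin{equation}\label{zn}
z_n\to v\ \text{ in }L^p(0,T;W_0^{1,p}),\qquad\alpha_n^{1/m}\|\nabla z_n\|_m\to0,\qquad\int\rho_n\big[\Gamma(u_n)\cdot\partial_tz_n\big]_-\to0,
\end{equation}
where $u_n=v_n-w_n-z_n$.

Put $\Theta_n=\varphi\,\omega_n\zeta_n$. Then $\Theta_n\to\varphi\omega$ in measure, and $\Dt\Theta_n$ is bounded in $L^q$. Moreover
\begin{equation}\label{bdd}
\limsup_n\big(\|\Theta_n\nabla u_n\|_X+\|\nabla\Theta_n\|_X\big)\le c,
\end{equation}
with $c$ independent of $K$, $L$ and $\theta$.

We apply Lemma \ref{chain} with $\sigma_n=S_n(\nabla v_n)-\pi_nI$:
\begin{multline*}
\int\sigma_n:\nabla\big(\Theta_n\Gamma(u_n)\big)=\int\rho_nH(u_n)\,\Dt\Theta_n\\
-\int\Theta_n\Gamma(u_n)\cdot\Big(\rho_n\Dt w_n+\rho_n\partial_tz_n+(\nabla z_n)\rho_nv_n+\alpha_n|v_n|^{m-1}v_n\Big).
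\end{multline*}
By Lemma \ref{dich}, the functions $\rho_nH(u_n)$ and $\rho_n|v_n||\Gamma(u_n)|$ tend to zero in measure. They are bounded in $L^\gamma$ and $L^{q'}$, respectively. So they tend to zero in $L^{q'}$ and $L^{p'}$, respectively. Together with Theorem \ref{dec}(c), \eqref{vanish} and \eqref{zn}, this shows that
\begin{equation}\label{key}
\limsup_n\int\sigma_n:\nabla\big(\Theta_n\Gamma(u_n)\big)\le0 .
\end{equation}

Now we insert the pressure decomposition. On $\{\Theta_n>0\}$,
\[
\sigma_n=B_n+S(\nabla v)-\pi_n^oI+\tau_n+r_n,
\]
where
\[
B_n=S_n(\nabla v_n)-S_n(\nabla z_n+W_n),\qquad r_n=S_n(\nabla z_n+W_n)-S_n(W_n)-S(\nabla v).
\]
We have $\limsup_n\|B_n\|_Y\le c$ independently of $K$, $L$ and $\theta$. Also $B_n+S(\nabla v)-S(\nabla v_n)\to0$ in measure.

The remainder $r_n$ tends to zero in $Y$. Indeed, the part coming from $S$ tends to zero in measure and is bounded by $c(|\nabla z_n|+|\nabla v|)^{p-1}$, by \eqref{S}. So it tends to zero in $L^{p'}$. The $Y$-norm of the other part is at most $c\,\alpha_n^{1/m}\|\nabla z_n\|_m$.

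The integral in \eqref{key} is the sum of
\begin{align*}
(I)&=\int(\tau_n+r_n):\nabla\big(\Theta_n\Gamma(u_n)\big),\\
(II)&=\int\Theta_n\big(B_n+S(\nabla v)\big):\nabla\big(\Gamma(u_n)\big),\\
(III)&=-\int\Theta_n\,\pi_n^o\Div\big(\Gamma(u_n)\big),\\
(IV)&=\int\big(B_n+S(\nabla v)-\pi_n^oI\big)\Gamma(u_n)\cdot\nabla\Theta_n .
\end{align*}
Theorem \ref{dec}(b) and \eqref{bdd} give $\limsup_n|(I)|\le c(L)\theta$.

In $(II)$ we replace $\nabla(\Gamma(u_n))$ by $\Psi(|u_n|)(\nabla v_n-\nabla z_n-W_n)$. By \eqref{Gamma}, \eqref{bdd} and Theorem \ref{dec}(c), the error is at most $c/L+o(1)$. After this replacement the part with $B_n$ is nonnegative, because $S_n$ is monotone. The part with $S(\nabla v)$ is equi-integrable. Hence
\[
\liminf_n\,(II)\ge\int\varphi\,\omega\,\av{\Psi(|\xi-v|)\,S(Z):(Z-\nabla v)}-\frac cL .
\]

The integrand of $(III)$ is equi-integrable by Theorem \ref{dec}(a) and \eqref{bdd}. The sequences $w_n$, $\nabla w_n$ and $\Theta_n(\pi_n-\pi_n^o)$ tend to zero in measure. Lemma \ref{dich} and $\nabla\Gamma(0)=I$ give
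\[
\lim_n\,(III)=-\int\varphi\,\omega\,\av{\varrho^\gamma\tr(Z-\nabla v)}=-\int\varphi\,\omega\,\mathcal C .
\]

In $(IV)$ we expand $\nabla\Theta_n$. The part with $\nabla\zeta_n$ tends to zero. The part with $\nabla\omega_n$ is at most $c(L)K^{-\delta}$ in the limit, by Theorem \ref{cut}(b) and $\pi_n^o\le\pi_n$. The part with $\nabla\varphi$ is equi-integrable, and the pressure drops out of its limit by Lemma \ref{dich}. So this part tends to $\int\omega\,\av{S(Z)\Gamma(\xi-v)}\cdot\nabla\varphi$.

Altogether, \eqref{key} yields
\begin{multline*}
\int\omega\Big(\varphi\,\av{\Psi(|\xi-v|)\,S(Z):(Z-\nabla v)}-\varphi\,\mathcal C+\av{\Psi(|\xi-v|)\,S(Z)(\xi-v)}\cdot\nabla\varphi\Big)\\
\le\frac cL+c(L)\big(\theta+K^{-\delta}\big).
\end{multline*}
The factor multiplying $\omega$ is integrable and does not depend on $K$ or $\theta$. Take $\theta=1/K$ and let $K\to\infty$, so that $\omega\to1$ in measure on $\Q'$. Then let $L\to\infty$. Since $0\le\Psi\le1$ and $\Psi\to1$ pointwise, we obtain condition (iii).

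By Lemma \ref{crit}, $(\rho_n,v_n,\nabla v_n)$ converges in measure. With \eqref{apriori} and \eqref{vanish} it follows that $S_n(\nabla v_n)\to S(\nabla v)$ and $\rho_nv_n\otimes v_n\to\rho v\otimes v$ in $L^1(\Q)$. Corollary \ref{osc}(a) and the bound in $L^\infty(0,T;L^1)$ give $\pi_n\to\rho^\gamma$ in $L^1((0,T)\times G')$ for all $G'\Subset G$. So the limit satisfies Definition \ref{def}(c), and (d) follows from Fatou's lemma. This proves Theorem \ref{main}.\qed

\section{Appendix: a chain rule in the presence of vacuum}

\begin{lemma}\label{chain}
Let $0\le\rho\in L^\infty(0,T;L^\gamma(G))$ and $v\in L^m(0,T;W^{1,m}(G))\cap L^{m+1}(\Q)$. Let $j\in L^2(\Q)$, $\sigma\in L^{m'}(\Q)$ and $f\in L^{(m+1)'}(\Q)$. Assume that
\[
\partial_t\rho+\Div j=0,\qquad\partial_t(\rho v)+\Div(v\otimes j)=\Div\sigma+f
\]
in the sense of distributions in $\Q$. Let $H\in C^2(\R^3)$ have bounded second derivatives. Let $\Theta\in C_c^\infty(\Q)$ be nonnegative, let $w$ be smooth, and put $u=v-w$. Then
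\begin{equation}\label{cr}
\begin{split}
\int\sigma:\nabla\big(\Theta\,\nabla H(u)\big)={}&\int H(u)\,(\rho\,\partial_t\Theta+j\cdot\nabla\Theta)\\
&+\int\Theta\,\nabla H(u)\cdot\big(f-\rho\,\partial_tw-(\nabla w)j\big).
\end{split}
\end{equation}
Suppose in addition that $H$ and $\nabla H$ are bounded. Then \eqref{cr} holds whenever $\Theta\ge0$ is bounded and compactly supported, $w,\nabla w,\nabla\Theta\in L^m$, and $\Dt w,\Dt\Theta\in L^q$.
\end{lemma}

\begin{proof}
The identity is linear in $H$, and $H+c|\cdot|^2$ is convex for large $c$. So we may assume that $H$ is convex. With $\tilde f=f-\rho\,\partial_tw-(\nabla w)j$ we have
\[
\partial_t(\rho u)+\Div(u\otimes j)=\Div\sigma+\tilde f .
\]
For a.e.\ $\tau$ the function $\bar u=u(\tau)$ belongs to $W^{1,m}\subset L^\infty$. Put $H_\tau=H(\bar u)+\nabla H(\bar u)\cdot(u-\bar u)$. Test the equation for $\rho u$ with $\Theta\nabla H(\bar u)$, and the one for $\rho$ with $\Theta(H(\bar u)-\nabla H(\bar u)\cdot\bar u)$. This shows that $t\mapsto\int_G\rho\,\Theta H_\tau$ is absolutely continuous, with derivative
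\begin{align*}
\ell(t,\tau)=\int_G\Big(&H_\tau(\rho\,\partial_t\Theta+j\cdot\nabla\Theta)+\Theta\,(u-\bar u)\cdot\nabla^2H(\bar u)(\nabla\bar u)j\\
&-\sigma:\nabla\big(\Theta\nabla H(\bar u)\big)+\Theta\nabla H(\bar u)\cdot\tilde f\Big)dx .
\end{align*}
Here all functions other than $\bar u$ are evaluated at time $t$.

By convexity $H_\tau\le H(u)$, with equality at $t=\tau$. So $E(t)=\int_G\rho\,\Theta H(u)$ satisfies
\[
E(\tau+h)-E(\tau)\ge\int_\tau^{\tau+h}\ell(t,\tau)\,dt
\]
for both signs of $h$ and a.e.\ $\tau$. The integral of the left-hand side over $\tau$ is zero. We divide by $|h|$ and let $h\to0$ from either side. Translations in time are continuous in the Lebesgue spaces involved, and $\frac12+\frac2m\le1$. We obtain $\int_0^T\ell(\tau,\tau)\,d\tau=0$, which is \eqref{cr}.

Under the additional assumptions, $\partial_tw$ and $\partial_t\Theta$ belong to $L^q$, because $v\in L^m$ and $m/2\ge q$. Mollify $w$ and $\Theta$ in space and time. Since $\rho\in L^{q'}$ and $H,\nabla H,\nabla^2H$ are bounded and continuous, every term of \eqref{cr} converges.
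\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AFN} A. Abbatiello, E. Feireisl, A. Novotn\'y, Generalized solutions to models of compressible viscous fluids, Discrete Contin. Dyn. Syst. 41 (2021).
\bibitem{AL} H. W. Alt, S. Luckhaus, Quasilinear elliptic-parabolic differential equations, Math. Z. 183 (1983).
\bibitem{Ba} J. M. Ball, A version of the fundamental theorem for Young measures, Lecture Notes in Physics 344, Springer, 1989.
\bibitem{Br} D. Breit, Existence theory for stochastic power law fluids, J. Math. Fluid Mech. 17 (2015).
\bibitem{BB} D. Bresch, C. Burtea, Global existence of weak solutions for the anisotropic compressible Stokes system, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 37 (2020).
\bibitem{BBS} D. Bresch, C. Burtea, M. Szlenk, Discontinuous shear-thickening asymptotic for power-law systems related to compressible flows, arXiv:2507.15410.
\bibitem{BJ} D. Bresch, P.-E. Jabin, Global existence of weak solutions for compressible Navier--Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor, Ann. of Math. 188 (2018).
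\bibitem{BLS} D. Bresch, C. Lacave, M. Szlenk, Dissipative solutions to a compressible non-Newtonian Korteweg system with density-dependent viscous stress tensor, arXiv:2601.19442.
\bibitem{BS} C. Burtea, M. Szlenk, Weak solutions to the Navier--Stokes equations for steady compressible non-Newtonian fluids, arXiv:2401.05328.
\bibitem{Ca} A. P. Calder\'on, Commutators of singular integral operators, Proc. Nat. Acad. Sci. USA 53 (1965).
\bibitem{DRW} L. Diening, M. R\r{u}\v{z}i\v{c}ka, J. Wolf, Existence of weak solutions for unsteady motions of generalized Newtonian fluids, Ann. Sc. Norm. Super. Pisa Cl. Sci. 9 (2010).
\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989).
\bibitem{Fe} E. Feireisl, Dynamics of Viscous Compressible Fluids, Oxford University Press, 2004.
\bibitem{FLM} E. Feireisl, X. Liao, J. M\'alek, Global weak solutions to a class of non-Newtonian compressible fluids, Math. Methods Appl. Sci. 38 (2015).
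\bibitem{FNP} E. Feireisl, A. Novotn\'y, H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, J. Math. Fluid Mech. 3 (2001).
\bibitem{FMP} I. Fonseca, S. M\"uller, P. Pedregal, Analysis of concentration and oscillation effects generated by gradients, SIAM J. Math. Anal. 29 (1998).
\bibitem{FMS} J. Frehse, J. M\'alek, M. Steinhauer, An existence result for fluids with shear dependent viscosity---steady flows, Nonlinear Anal. 30 (1997).
\bibitem{La} O. A. Ladyzhenskaya, The Mathematical Theory of Viscous Incompressible Flow, Gordon and Breach, 1969.
\bibitem{Lan} R. Landes, On the existence of weak solutions for quasilinear parabolic initial-boundary value problems, Proc. Roy. Soc. Edinburgh Sect. A 89 (1981).
\bibitem{LYZ} S. Li, J. Yang, Y. Zhu, Existence of weak solutions to a power-law model for compressible non-Newtonian fluids on 1D unbounded domain, arXiv:2608.00689.
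\bibitem{JL} J.-L. Lions, Quelques m\'ethodes de r\'esolution des probl\`emes aux limites non lin\'eaires, Dunod, 1969.
\bibitem{PL} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 2, Oxford University Press, 1998.
\bibitem{MNRR} J. M\'alek, J. Ne\v{c}as, M. Rokyta, M. R\r{u}\v{z}i\v{c}ka, Weak and Measure-valued Solutions to Evolutionary PDEs, Chapman \& Hall, 1996.
\bibitem{Ma} A. E. Mamontov, On the global solvability of the multidimensional Navier--Stokes equations of a nonlinearly viscous fluid I, II, Sibirsk. Mat. Zh. 40 (1999).
\bibitem{NS} A. Novotn\'y, I. Stra\v{s}kraba, Introduction to the Mathematical Theory of Compressible Flow, Oxford University Press, 2004.
\bibitem{PS} M. Pokorn\'y, M. Szlenk, Weak solutions for the Stokes system for compressible non-Newtonian fluids with unbounded divergence, arXiv:2208.03978.
\bibitem{Wo} J. Wolf, Existence of weak solutions to the equations of non-stationary motion of non-Newtonian fluids with shear rate dependent viscosity, J. Math. Fluid Mech. 9 (2007).
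\end{thebibliography}

\end{document}
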